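\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Real}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\tS}{\tilde S}
\newcommand{\epsi}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Lipschitz metric for systems of conservation laws]{Lipschitz metric for $n\times n$ conservation laws and data of unbounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the semigroup of a strictly hyperbolic $n\times n$ system $u_t+f(u)_x=0$ with genuinely nonlinear or linearly degenerate fields is Lipschitz continuous for the metric $d(u,\bar u)=\sup_{x<y}\abs{\int_x^y(u-\bar u)}$. With this metric we extend the semigroup of every genuinely nonlinear system, with or without Riemann invariants, to a domain containing data of locally unbounded variation. For an open set of fluxes the domain contains a ball of $L^\infty$.
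\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Cauchy problem for a strictly hyperbolic system of conservation laws
\begin{equation}\label{eq:cl}
u_t+f(u)_x=0,\quad u|_{t=0}=u_0,\qquad u(t,x)\in\Real^n,
\end{equation}
is well understood when $u_0$ has small total variation. Global solutions exist \cite{Glimm}, they form a semigroup $S_t$ that is Lipschitz continuous in $L^1$ \cite{BLY,B}, and they are unique \cite{BDL}. Whether $S_t$ extends to a domain of bounded functions with unbounded variation is described in \cite{BMV} as a major open problem.

The answer is positive for scalar equations \cite{Kru} and for Temple systems \cite{BG,Bi}. For genuinely nonlinear $2\times2$ systems, Glimm and Lax \cite{GL} constructed solutions for all small bounded data, see also \cite{BCM}. Uniqueness was obtained by Bressan, Marconi, and Vaidya \cite{BMV} when the variation decays fast, and by Cheng, Faile, and Krupa \cite{CFK} for Sobolev data. Other results on $2\times2$ systems with infinite variation can be found in \cite{ChFK,Glass,HJ}. All these systems have Riemann coordinates, so that waves are produced only at third order.

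For $n\geq3$ this is exceptional. An example is the flux
\begin{equation}\label{eq:example}
f_i(u)=\lambda_i^0u_i+\tfrac12u_i^2+\kappa u_ju_k,\qquad\{i,j,k\}=\{1,2,3\},
\end{equation}
which has no Riemann coordinates if $\kappa\neq0$. Waves are then produced at second order. In $3\times3$ systems, resonance can amplify the variation and the amplitude of small solutions by arbitrarily large factors \cite{JMR}. Existence beyond Glimm's regime was studied by Cheverry \cite{Che}, but we know of no well-posedness theorem for a general system and data of locally unbounded variation. We prove such a theorem here.

The role of the metric can be seen from the differential inequality
\begin{equation}\label{eq:nagumo}
\dot D\leq\frac\beta tD,\qquad t>0,
\end{equation}
which is what scaling suggests for the distance $D(t)$ between two solutions with the same rough data. For the local $L^1$ distance we only know that $D(t)\to0$ as $t\to0$, and this does not exclude $D=t^\beta$, however small $\beta>0$ is. If instead $D(t)=O(t)$ and $\beta<1$, then $D=0$, as in Nagumo's uniqueness criterion. The bound $D(t)=O(t)$ is automatic for
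\begin{equation}\label{eq:d}
d(u,\bar u)=\sup_{x<y}\Big|\int_x^y(u-\bar u)\,dz\Big|,
\end{equation}
because the flux is bounded. Thus we need to know that $S_t$ is Lipschitz continuous for $d$. Equivalently, we need stability in the sup norm for the Hamilton--Jacobi system $U_t+f(U_x)=0$, which has no comparison principle.

Our approach has a formal parallel in the work of Bressan, Holden, and Raynaud \cite{BHR} on the Hunter--Saxton equation. They follow cumulative quantities along characteristics, and they measure a variation of the solution only after removing the part that is a relabeling of the characteristics. Let us do this formally for \eqref{eq:cl}. Let $y(t,\xi)$ be the characteristics of the $i$th family, $\omega=u(t,y)$, and $Z=\int_{-\infty}^yu\,dx$. Then
\begin{equation}\label{eq:lag}
y_t=\lambda_i(\omega),\qquad Z_t=\lambda_i(\omega)\omega-f(\omega),\qquad l_i(\omega)\cdot\omega_t=0,
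\end{equation}
where $\lambda_i$ and $l_i$ are the $i$th eigenvalue and left eigenvector of $Df$. An infinitesimal relabeling is a multiple of $(y_\xi,Z_\xi)=y_\xi(1,\omega)$. What remains of a variation $(\delta y,\delta Z)$ is therefore $R=\delta Z-\omega\,\delta y$, and \eqref{eq:lag} gives
\[
R_t=(\lambda_i-Df)\delta\omega-\omega_t\,\delta y,\qquad\text{so that}\qquad l_i(\omega)\cdot R_t=0.
\]
The variation $\delta\omega$ has dropped out. Hence $l_i\cdot R$ changes by at most a multiple of $\sup\abs R$ times the variation of $\omega$ along the characteristic. The distance generated by the seminorm $\sup\abs R$ is equivalent to \eqref{eq:d}.

In Theorem \ref{th:lip} we prove a corresponding bound for finite differences and in the presence of shocks. For data of small variation we obtain
\[
d(S_tu_0,S_t\bar u_0)\leq C\,d(u_0,\bar u_0)\quad\text{for all }t\geq0,
\]
with $C$ close to one. Each field may be genuinely nonlinear or linearly degenerate, so the equations of gas dynamics are included. Estimates in negative norms are classical for scalar equations, see \cite{NT}, and duality was used for Temple systems in \cite{Hei}. For general systems the estimate appears to be new. By way of \eqref{eq:nagumo}, it gives uniqueness and H\"older stability among small solutions whose variation at time $t$ is small on intervals of length proportional to $t$, see Theorem \ref{th:uniq}.

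In Theorem \ref{th:exist} we construct global solutions in this class when all fields are genuinely nonlinear. There are two cases.
\begin{enumerate}
\item[(A)] If the quadratic coupling between the fields is weak, then every $u_0$ that is small in $L^\infty$ is allowed. This is an open condition on $f$, and it holds for \eqref{eq:example} when $\kappa$ is small.
\item[(B)] For an arbitrary flux, the variation of $u_0$ may accumulate on any closed set of Assouad dimension less than $1/2$. For instance, $u_0$ may oscillate like $\epsi\sin(\log\abs x)$, or take arbitrary small constant values on the gaps of a Cantor set with ratio $1/5$.
\end{enumerate}
The existence part of (A) is close to the results of \cite{Che} on weak quadratic interactions, and in that case our contribution is uniqueness and stability. In case (B) existence is also new, to our knowledge. We do not treat a whole ball of $L^\infty$ for strongly coupled systems, and we do not know whether the value $1/2$ is optimal.

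In Section \ref{sec:top} we show that the extended semigroup maps weakly convergent data to strongly convergent solutions.

\section{Solutions of small variation in Lagrangian coordinates}

\subsection{Functional setting}\label{sub:set}

Let $f$ be smooth and strictly hyperbolic on a ball around the origin, and let each field be genuinely nonlinear or linearly degenerate. After subtracting a constant from $f$, rescaling time, and changing $u$ linearly, we may assume that
\[
f(0)=0,\qquad Df(0)=\diag(\lambda_1^0,\dots,\lambda_n^0),\qquad-\tfrac12\leq\lambda_1^0<\dots<\lambda_n^0\leq\tfrac12,
\]
and that $\partial_i^2f_i(0)=1$ for every genuinely nonlinear field. We use the norm $\abs u=\max_i\abs{u_i}$, so that $\abs{f(u)-f(v)}\leq\abs{u-v}$ near the origin. We write $\TV(u;F)=\abs{Du}(F)$.

Unless otherwise stated, constants depend only on $n$, the radius of the ball, a bound for the $C^5$ norm of $f$, and a lower bound for the gaps $\lambda_{i+1}^0-\lambda_i^0$. The coupling between the fields is measured by
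\[
\kappa=\max\{\abs{\partial_j\partial_kf_i(0)}\mid(j,k)\neq(i,i)\}.
\]
If some field is linearly degenerate, we add $1$ to this value. We normalize the right and left eigenvectors $r_i$ and $l_i$ so that their $i$th component is $1$. Then $r_i(0)=l_i(0)=e_i$, and differentiation of the eigenvalue equations at the origin gives
\begin{equation}\label{eq:eig}
\abs{Dr_i}+\abs{Dl_i}+\sum_{j\neq i}\abs{r_j\cdot\nabla\lambda_i}\leq C(\kappa+\abs u).
\end{equation}

\begin{definition}
An admissible solution is a bounded weak solution of \eqref{eq:cl} such that $t\mapsto u(t)$ is weak-$*$ continuous, $u(t)$ has locally bounded variation, locally uniformly in $t>0$, and the Liu condition holds at all points of approximate jump.
\end{definition}

We use the following known facts, valid for some $\delta_0>0$. We will reduce $\delta_0$ finitely many times.

\smallskip\noindent(S1) For $u_0\in L^1$ with $\TV(u_0)\leq\delta_0$, the trajectory $S_tu_0$ is an admissible solution with $\TV(S_tu_0)\leq C\TV(u_0)$. It is Lipschitz continuous in $L^1$ with respect to $t$ and $u_0$, and the speed of propagation is less than one \cite{B}.

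\smallskip\noindent(S2) Let $u$ be admissible for $s\leq t\leq s'$. Assume that $\norm{u(t)}_{L^\infty}$, and the variation of $u(t)$ on all intervals of some fixed length, are at most $\delta_0/4$. If $\TV(u(s)\chi_{(b,c)})\leq\delta_0$, then
\[
u(t)=S_{t-s}\big(u(s)\chi_{(b,c)}\big)\quad\text{on }(b+t-s,\,c-t+s).
\]
This is the local form of the theorem of Bressan and De Lellis \cite{BDL}. They show that $\norm{u(t+h)-S_hu(t)}_{L^1}=o(h)$ for almost every $t$ by adding estimates on subintervals. Their proof therefore applies on small triangles of determinacy, and (S2) follows by covering.

\subsection{Front tracking}

In the rest of this section, $u_0$ is right continuous with compact support, $u(t)=S_tu_0$, and
\begin{equation}\label{eq:aV}
\norm{u_0}_{L^\infty}\leq a,\qquad\TV(u_0)\leq V,\qquad0<a\leq V\leq\delta_0.
\end{equation}
For any partition of $\Real$ into closed intervals $I_k$ of length $\tau$, we put
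\[
\Gamma_\tau=\sum_k\TV(u_0;I_k)^2\leq CV^2.
\]
Let $u^\nu$, with $\nu\to0$ along a sequence, be the front tracking approximations of \cite[Chapter 7]{B} with data $u_0(\nu\lfloor x/\nu\rfloor)$. They converge to $u(t)$ in $L^1$ for every $t$. Put $a_\nu=\sup\abs{u^\nu}$. We parametrize the $k$th wave curve by the jump $\sigma$ of $u_k$, which we call the strength. Non-physical fronts form an extra family with speed $3/4$, and their strength is the size of the jump. The approximations have the following properties.

\smallskip\noindent(F1) A physical $k$-front with states $u^\pm$ has a nominal speed $\Lambda_k(u^-,\sigma)$, where $\Lambda_k$ is Lipschitz continuous. This is $\lambda_k(u^+)$ for a rarefaction front and the Rankine--Hugoniot speed otherwise. The actual speed $\dot x$ differs from it by at most $\nu$, and
\[
\lambda_k(u^+)-C\nu\leq\dot x\leq\lambda_k(u^-)+C\nu,\qquad\abs{\dot x[u]-[f(u)]}\leq C\nu\abs\sigma.
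\]
At every time the non-physical fronts have total strength at most $\nu$.

\smallskip\noindent(F2) There are finitely many interactions, each with two incoming fronts, of strengths $\sigma'$ and $\sigma''$ say. An incoming family leaves with at most one front, and outgoing fronts of the same family have the same sign. The non-physical strength changes by at most $C\abs{\sigma'\sigma''}$. In each physical family the sum of the strengths changes by at most
\begin{equation}\label{eq:int}
C(\kappa+a_\nu)\abs{\sigma'\sigma''}.
\end{equation}
Indeed, the simplified Riemann solver does not change this sum. For the accurate solver, the quadratic term in Glimm's interaction estimate is given by a bracket $[r_j,r_k]$, and the remainder is $O(a_\nu\abs{\sigma'\sigma''})$ \cite[Section 9.9]{Daf}. Thus \eqref{eq:int} follows from \eqref{eq:eig}.

\smallskip\noindent(F3) The total strength $\sum\abs\sigma$ is at most $CV$ at every time. For $\nu\leq\tau$, the sum of $\abs{\sigma'\sigma''}$ over the interactions up to time $\tau$ is at most $C\Gamma_\tau$. This is Glimm's estimate, applied on trapezoids of height $\tau$. (Two contacts of the same family simply merge, and we do not count such collisions.)

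\smallskip
Fix $i$, and call a front transversal if it is not of family $i$. Let $\gamma$ be a polygonal curve whose speed is $\lambda_i^0+O(V)$. Then
\begin{equation}\label{eq:cross}
\text{the transversal fronts that meet $\gamma$ have total strength at most $CV$.}
\end{equation}
To see this, consider for each $k\neq i$ the total strength of the $k$-fronts on the side from which they approach $\gamma$. It loses the strength of each front that reaches $\gamma$, and it gains at most $C\abs{\sigma'\sigma''}$ at an interaction. By the same argument, a non-physical front meets a total strength of at most $CV$, so its own strength varies by a bounded factor. As it meets $\gamma$ at most once, the non-physical fronts contribute at most $C\nu$ to \eqref{eq:cross}.

\subsection{Characteristics}\label{sub:char}

We use a version of the approximate characteristics of \cite{GL} and \cite[Chapter 10]{B}. A \emph{path} consists, at each time, of a gap between consecutive fronts and a point $\gamma^\nu(t)$ in the closure of this gap. We denote the state in the gap by $\omega^\nu(t)$. Starting from a point $(T,x)$ that is not on a front, we move backward in time with speed $\lambda_i(\omega^\nu)$, subject to three rules.
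\begin{enumerate}
\item The path crosses every transversal front that it meets.
\item If it meets an $i$-front, it follows this front and stays in the same gap.
\item If it reaches an interaction point with no outgoing $i$-front on its left, it continues immediately to the left of the incoming $i$-fronts. Otherwise it continues immediately to their right. If there is no incoming $i$-front, it takes the gap that separates the faster incoming fronts from the slower ones.
\end{enumerate}
By (F1), the second rule applies only when the speed of the front is within $C\nu$ of $\lambda_i(\omega^\nu)$. Hence
\begin{equation}\label{eq:speed}
\dot\gamma^\nu=\lambda_i(\omega^\nu)+O(\nu).
\end{equation}
The rules preserve the order of paths. Let $U(t,x)=\int_{-\infty}^xu(t,z)\,dz$, and define $U^\nu$ in the same way. Then $U^\nu(t)\to U(t)$ uniformly.

\begin{lemma}\label{lem:char}
We have $a_\nu\leq Ca$ for small $\nu$. Given $T>0$, for almost every $x$ there are a Lipschitz curve $\gamma$ and a function $\omega$ on $[0,T]$ with $\gamma(T)=x$ and $\omega(T)=u(T,x)$, such that
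\begin{gather}
\dot\gamma=\lambda_i(\omega),\qquad\frac d{dt}U(t,\gamma(t))=\lambda_i(\omega)\omega-f(\omega)\quad\text{a.e.},\label{eq:char}\\
\abs\omega\leq Ca,\qquad\TV(\omega)\leq CV,\qquad\abs{\omega_i(t)-\omega_i(T)}\leq CaV.\label{eq:charbd}
\end{gather}
\end{lemma}

\begin{proof}
The state $\omega^\nu$ changes only under the first and the third rule. In both cases its jump is a sum of jumps across transversal fronts that meet the path, with one exception. The path may reach an interaction point from the inside of a fan of $i$-fronts. Then both incoming fronts are transversal, by (F2), and there is an additional jump of at most $C\abs{\sigma'\sigma''}\leq Ca_\nu\abs{\sigma'}$.

Across a physical transversal front we have $\abs{[u_i]}\leq Ca_\nu\abs\sigma$. Thus \eqref{eq:cross} gives
\[
\TV(\omega^\nu)\leq CV,\qquad\TV(\omega_i^\nu)\leq C(a_\nu V+\nu).
\]
Since $\abs{\omega^\nu(0+)}\leq Ca$, and since $i$, $T$, and $x$ are arbitrary, we get $a_\nu\leq C(a+a_\nu V+\nu)$. This proves the first claim.

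We have $U^\nu(t,\gamma^\nu)=\sum_\alpha(\gamma^\nu-x_\alpha)[u]_\alpha$, where the sum is over the fronts to the left of the gap. By (F1),
\begin{equation}\label{eq:dU}
\frac d{dt}U^\nu(t,\gamma^\nu)=\dot\gamma^\nu\omega^\nu-f(\omega^\nu)+O(\nu).
\end{equation}
Along a subsequence, $u^\nu(T,x)\to u(T,x)$ for almost every $x$. For such $x$, Helly's theorem gives a further subsequence along which $\omega^\nu$ converges everywhere. We pass to the limit in \eqref{eq:speed} and \eqref{eq:dU}.
\end{proof}

Bounds of the form $\norm{S_tu_0}_{L^\infty}\leq Ca$ go back to Young \cite{Young}. We also have to follow one solution along a characteristic of another. Such a curve may cross the same $i$-wave many times, so we do not try to bound the variation of $u$ along it. We bound the variation of the flux through it. For a scalar estimate of this kind, see \cite{DMS}.

\begin{lemma}\label{lem:flux}
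Let the $i$th field be genuinely nonlinear. Let $\gamma$ be a Lipschitz curve on $[0,T]$ with $\dot\gamma=\lambda_i^0+O(V)$ and $\TV(\dot\gamma)\leq1$. Then $h=\frac d{dt}U(t,\gamma(t))$ satisfies $\TV(h)\leq CV$. For almost every $t$ there is a state $v$ with $\abs v\leq Ca$ and $h(t)=\dot\gamma(t)v-f(v)$.
\end{lemma}

\begin{proof}
Let $\gamma_\nu$ be polygonal interpolants of $\gamma$ with mesh tending to zero. Denote by $N(y)$ the sum of $\abs\sigma$ over all crossings of $\gamma_\nu+y$ by fronts. We have
\[
\int N(y)\,dy=\int_0^T\sum_\alpha\abs{\sigma_\alpha}\abs{\dot x_\alpha-\dot\gamma_\nu}\,dt\leq CVT.
\]
After translating $\gamma_\nu$ by at most $\sqrt\nu$, we may therefore assume that $N=N(0)\leq CVT/\sqrt\nu$. We may also assume that $\gamma_\nu$ avoids the interaction points, has no corner on a front, and does not run along a front.

Put $h_\nu=\dot\gamma_\nu u^\nu-f(u^\nu)$, evaluated on $\gamma_\nu$. Corners and transversal fronts contribute at most $CV$ to $\TV(h_\nu)$. A crossing by an $i$-front $\alpha$ with nominal speed $\Lambda_\alpha$ contributes at most $C\abs{\sigma_\alpha}(\abs{\Lambda_\alpha-\dot\gamma_\nu}+\nu)$. To add up these terms, we use
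\[
\Psi(t)=\sum_{x_\alpha<\gamma_\nu}\abs{\sigma_\alpha}(\Lambda_\alpha-\dot\gamma_\nu)_++\sum_{x_\alpha>\gamma_\nu}\abs{\sigma_\alpha}(\dot\gamma_\nu-\Lambda_\alpha)_+,
\]
where the sums run over the $i$-fronts. Clearly $0\leq\Psi\leq CV$. At a crossing, $\Psi$ decreases by at least $\abs{\sigma_\alpha}(\abs{\Lambda_\alpha-\dot\gamma_\nu}-2\nu)$. At a corner, it increases by at most $CV\abs{[\dot\gamma_\nu]}$.

At an interaction, the nominal speeds of an incoming and the outgoing $i$-front differ by at most a constant times the strength of the other incoming front. This holds because $\Lambda_i$ is Lipschitz continuous. Together with (F2), it shows that $\Psi$ increases by at most $C\abs{\sigma'\sigma''}$. Consequently
\[
\TV(h_\nu)\leq CV+C\nu N\leq CV(1+T\sqrt\nu).
\]
A subsequence of $h_\nu$ converges almost everywhere, and by the computation \eqref{eq:dU} its limit is $h$. For $v$ we take a limit point of $u^\nu(t,\gamma_\nu(t))$.
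\end{proof}

\section{A Lipschitz metric}

We define $d$ by \eqref{eq:d}, and we allow the value $+\infty$. If $W_x=u-\bar u$, then $d(u,\bar u)=\max_i(\sup W_i-\inf W_i)$. We will repeatedly use the inequality
\begin{equation}\label{eq:parts}
\Big|\int_s^t\phi\,\dot Y\,dt'\Big|\leq\big(2\sup\abs\phi+\TV(\phi)\big)\sup\abs Y
\end{equation}
for scalar functions, which follows by integration by parts.

\begin{theorem}\label{th:lip}
Let $u_0,\bar u_0\in L^1$ both satisfy \eqref{eq:aV}, and put $W(t,x)=\int_{-\infty}^x(S_tu_0-S_t\bar u_0)\,dz$. For all $i$, $x$, and $t\geq0$ we have
\begin{equation}\label{eq:max}
\inf W_i(0,\cdot)-e\leq W_i(t,x)\leq\sup W_i(0,\cdot)+e,
\end{equation}
where $e=C(\kappa+a)V\,d(u_0,\bar u_0)$. In particular,
\[
d(S_tu_0,S_t\bar u_0)\leq\big(1+C(\kappa+a)V\big)\,d(u_0,\bar u_0).
\]
\end{theorem}

\begin{proof}
By the $L^1$ continuity of $S_t$, we may assume that the data have compact support. Write $W=U-\bar U$. The supremum $D$ of $\abs W$ over all $t\geq0$ and $x$ is finite by (S1). It suffices to prove \eqref{eq:max} at a time $T$, for almost every $x$, with $e=C(\kappa+a)VD$. Indeed, for small $\delta_0$ this gives $D\leq2\sup\abs{W(0,\cdot)}\leq2d(u_0,\bar u_0)$.

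\emph{Genuinely nonlinear fields.} Let $(\gamma,\omega)$ be the characteristic of $\bar u$ that ends at $(T,x)$, and put $g=\frac d{dt}W(t,\gamma(t))$. By Lemmas \ref{lem:char} and \ref{lem:flux}, we have $\sup\abs g+\TV(g)\leq CV$. Moreover, for almost every $t$ there is a vector $w=O(a)$ with
\[
g=-\big(f(\omega+w)-f(\omega)-\lambda_i(\omega)w\big).
\]
Let $w^\perp$ consist of the components $w_j$ with $j\neq i$. Taylor's formula gives
\begin{align*}
l_i(\omega)\cdot g&=-\tfrac12w_i^2+O\big(\kappa\abs w\abs{w^\perp}+a\abs w^2\big),\\
g_j&=(\lambda_i^0-\lambda_j^0)w_j+O(a\abs w).
\end{align*}
The second line shows that $\abs{w^\perp}\leq C\abs g+Ca\abs{w_i}$. Inserting this in the first line and using Young's inequality, we find
\begin{equation}\label{eq:quad}
l_i(\omega)\cdot g\leq-\tfrac18w_i^2+C(\kappa+a)\abs g^2.
\end{equation}
Now $g$ is the derivative of a function bounded by $D$. Hence \eqref{eq:parts}, \eqref{eq:eig}, and \eqref{eq:charbd} yield
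\begin{equation}\label{eq:two}
\int_0^T\abs g^2dt\leq CVD,\qquad\Big|\int_0^T(e_i-l_i(\omega))\cdot g\,dt\Big|\leq C(\kappa+a)VD.
\end{equation}
It follows that
\[
W_i(T,x)-W_i(0,\gamma(0))=\int_0^Tg_i\,dt\leq C(\kappa+a)VD.
\]
This is the upper bound. The lower bound follows by exchanging $u$ and $\bar u$.

\emph{Linearly degenerate fields.} Let $(\gamma,\omega)$ and $(\bar\gamma,\bar\omega)$ be the characteristics of $u$ and $\bar u$ that end at $(T,x)$. Put $y=\gamma-\bar\gamma$ and $Z=U(t,\gamma)-\bar U(t,\bar\gamma)$. We remove from $\dot Z$ the part that is due to the displacement $y$. By \eqref{eq:char}, what remains is
\[
\dot Z-\bar\omega\dot y=G(\omega,\bar\omega):=\lambda_i(\omega)(\omega-\bar\omega)-f(\omega)+f(\bar\omega).
\]
To first order, $G_j=(\lambda_i^0-\lambda_j^0)(\omega_j-\bar\omega_j)$. Hence $(\bar\omega,\omega_i,G^\perp)$ are coordinates near the origin of $\Real^{2n}$.

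If $\omega$ lies on the integral curve of $r_i$ through $\bar\omega$, the two states form a contact discontinuity, so that $G=0$ and $\lambda_i(\omega)=\lambda_i(\bar\omega)$. These pairs are parametrized by $(\bar\omega,\omega_i)$, and so they make up the set $\{G^\perp=0\}$. By Hadamard's lemma,
\[
G_i=P(\omega,\bar\omega)\cdot G^\perp,\qquad\dot y=\lambda_i(\omega)-\lambda_i(\bar\omega)=Q(\omega,\bar\omega)\cdot G^\perp
\]
with smooth $P$ and $Q$. We have $P(0,0)=0$, because $G_i$ vanishes to second order.

Let $X(t)=\int_T^tG\,dt'$ and $X^*=\sup\abs X$. Since $y(T)=0$, three applications of \eqref{eq:parts} give
\[
\abs y\leq CX^*,\qquad\abs{X_i}\leq CVX^*,\qquad\abs{Z(t)-Z(T)-X(t)}\leq CVX^*.
\]
In addition, $\abs{Z(t)-W(t,\gamma(t))}\leq Ca\abs{y(t)}$. Therefore
\[
W(t,\gamma(t))-W(T,x)=X(t)+O(VX^*).
\]
This shows first that $X^*\leq4D$, and then that $\abs{W_i(T,x)-W_i(0,\gamma(0))}\leq CVD$. As $\kappa\geq1$ in this case, the proof is complete.
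\end{proof}

The negative term in \eqref{eq:quad} gives a decay estimate that does not depend on the support of the data. It should be compared with \cite{Liu} for compactly supported data and with \cite{Temple} and \cite[Chapter XII]{Daf} for $n=2$.

\begin{proposition}\label{prop:decay}
Let all fields be genuinely nonlinear. If $u_0\in L^1$ and $\TV(u_0)\leq\delta_0$, then
\[
\norm{S_tu_0}_{L^\infty}\leq C\big(d(u_0,0)/t\big)^{1/2}.
\]
\end{proposition}

\begin{proof}
We may again assume compact support. In the previous proof, let $u$ be the zero solution and let $\bar u(t)=S_tu_0$. Then we can take $w=-\omega$, and \eqref{eq:quad} and \eqref{eq:two} give $\int_0^T\omega_i^2\,dt\leq Cd(u_0,0)$. By the last bound in \eqref{eq:charbd}, the function $b(t)=\norm{S_tu_0}_{L^\infty}$ satisfies
\[
b(T)\leq C(d(u_0,0)/T)^{1/2}+C\delta_0b(0).
\]
We apply this on the time interval $[t/2,t]$ and use Theorem \ref{th:lip}. After reducing $\delta_0$, we get $b(t)\leq C(d(u_0,0)/t)^{1/2}+\frac12b(t/2)$. Since $b$ is bounded, iteration gives the result.
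\end{proof}

\section{Semigroup of solutions with unbounded variation}

\subsection{Uniqueness and stability}

Let $\delta_1=\delta_0/20$.

\begin{definition}
Given $0<\vartheta\leq1$ and $0<a\leq\delta\leq\delta_1$, the class $\K(\vartheta,\delta,a)$ consists of the admissible solutions such that, for all $t>0$,
\[
\norm{u(t)}_{L^\infty}\leq a,\qquad\TV(u(t);I)\leq\delta\quad\text{for every interval with }\abs I<\vartheta t.
\]
The set $\D=\D(\vartheta,\delta,a)$ consists of the initial data of the global solutions in this class.
\end{definition}

The class is invariant under translations in $x$, forward translations in $t$, and dilations of $(t,x)$.

\begin{theorem}\label{th:uniq}
There is a constant $C_1$ with the following property. Put $\beta=C_1(\kappa+a)\delta/\vartheta$. For $u,\bar u\in\K(\vartheta,\delta,a)$, the distance $D(t)=d(u(t),\bar u(t))$ satisfies
\begin{equation}\label{eq:growth}
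D(t)\leq2(t/s)^\beta D(s),\qquad0<s\leq t,
\end{equation}
as long as both solutions are defined. If $\beta<1$, then
\begin{equation}\label{eq:holder}
D(t)\leq10\max\big\{D(0),\,(at)^\beta D(0)^{1-\beta}\big\}.
\end{equation}
In particular, a solution in $\K(\vartheta,\delta,a)$ is then determined by its initial data.
\end{theorem}

\begin{proof}
Let $W$ be a Lipschitz function with $W_x=u-\bar u$ and $W_t=f(\bar u)-f(u)$. Fix $s>0$ and $x$, and put $\tau=\vartheta s/3$ and $I=(x-\tau,x+\tau)$. The functions $u(s)\chi_I$ and $\bar u(s)\chi_I$ have variation at most $3\delta$, and their distance is at most $D(s)$. By (S2), on the triangle with base $I$, the potential associated with them in Theorem \ref{th:lip} equals $W-W(s,x-\tau)$.

Thus, for $s\leq t\leq s+\tau$, the value $W_i(t,x)$ lies within $C(\kappa+a)\delta D(s)$ of the range of $W_i(s,\cdot)$. As $x$ is arbitrary,
\[
D(t)\leq\big(1+C(\kappa+a)\delta\big)D(s)\quad\text{for }s\leq t\leq(1+\vartheta/3)s.
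\]
Iteration gives \eqref{eq:growth}. Since $\abs{W_t}\leq2a$, we also have $D(s)\leq D(0)+4as$. If $0<D(0)<\infty$, we obtain \eqref{eq:holder} by using this bound up to $s=D(0)/a$ and \eqref{eq:growth} afterwards. If $D(0)=0$, then $D(t)\leq8at^\beta s^{1-\beta}$, and we let $s\to0$.
\end{proof}

When $\beta<1$, we therefore have a semigroup $\tS_t\colon\D\to\D$. It agrees with $S_t$ on integrable data of sufficiently small variation. It remains to show that $\D$ contains much more than these data.

\subsection{Transport and decay of waves}

From now until the end of this section, all fields are genuinely nonlinear. For a scalar function $v$ and $h>0$, let
\[
\Phi_h(v;F)=(Dv-h^{-1}dx)^+(F),
\]
and put $\Phi_0=0$. The next lemma is a form of the decay of positive waves \cite{GL,BC,BY}. We prove it because we need to know how the errors depend on $\kappa$ and $\Gamma_\tau$.

\begin{lemma}\label{lem:waves}
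Let $u_0$ have compact support and satisfy \eqref{eq:aV}. Let $u(t)=S_tu_0$ and $\tau>0$, and put
\[
\mathcal E=C(\kappa+a)\Gamma_\tau+CaV,\qquad\eta=C(\kappa+a)V.
\]
(i) If $F$ is a finite union of intervals and $F^*=F-\lambda_i^0\tau+[-Ca\tau,Ca\tau]$, then
\[
\TV(u_i(\tau);F)\leq\TV(u_{0,i};F^*)+\mathcal E.
\]
(ii) If $h\geq0$ and $h'=(h+\tau)/(1+\eta)$, then
\[
\Phi_{h'}(u_i(\tau);\Real)\leq\Phi_h(u_{0,i};\Real)+\mathcal E.
\]
\end{lemma}

\begin{proof}
Fix $N$ non-overlapping intervals whose endpoints are not on fronts and are points where $u^\nu(\tau)\to u(\tau)$. Let $\Delta_l$ be the increment of $u_i^\nu(\tau)$ over the $l$th interval. From the endpoints we draw the backward paths of Section \ref{sub:char}. They bound $N$ strips which have no front in common. For the $l$th strip, let $z_l(t)$ be its width, $M_l(t)$ the signed sum of the strengths of its $i$-fronts, and $K_l(t)$ the total strength of its physical transversal fronts. We make three observations.

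First, no $i$-front crosses a path. By the third rule, $M_l$ changes only by the amounts \eqref{eq:int} produced at interactions. The total strength of the $i$-fronts in the strip can increase only by the same amounts. Summed over all strips, these amounts are at most $C(\kappa+a)\Gamma_\tau$.

Second, $\Delta_l=M_l(\tau)+O(aK_l(\tau)+\nu)$. At time zero, the $i$-fronts issuing from a jump have a common sign, and their strengths add up to $[u_i]+O(a\abs{[u]})$. Fill in the jumps of the graph of $u^\nu_{0,i}$ by vertical segments. Up to errors whose sum is at most $CaV$, the numbers $M_l(0+)$ are the increments $q_l$ along non-overlapping arcs of this graph, lying over the bases of the strips. After moving their endpoints horizontally by at most $\nu$, we may take these arcs on the filled graph of $u_{0,i}$.

Third, $[\lambda_i]=\sigma(1+O(a))$ across an $i$-front, while $[\lambda_i]=O((\kappa+a)\abs\sigma)$ across a physical transversal front, by \eqref{eq:eig}.

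Together with \eqref{eq:speed}, these observations give numbers $e_l\geq0$ with $\sum e_l\leq\mathcal E+CN\nu$ such that
\begin{equation}\label{eq:strip}
\abs{\Delta_l-q_l}\leq e_l,\qquad\dot z_l\geq\Delta_l-e_l-C(\kappa+a)K_l.
\end{equation}
The paths have speed $\lambda_i^0+O(a)$. Hence (i) follows from the first inequality, applied to intervals in a small neighborhood of $F$, when $\nu\to0$.

To prove (ii), let $z_l^*=\max z_l$. We apply \eqref{eq:cross} to the left path translated by $y$, and integrate over $0<y<z_l^*$. Since the relative speed of a transversal front is bounded below, this gives $\int_0^\tau K_l\,dt\leq CVz_l^*$.

Suppose that $\Delta_l>e_l$. Integrating \eqref{eq:strip} from the time at which $z_l$ is maximal, we get $z_l(\tau)\geq(1-\eta/2)z_l^*\geq z_l^*/2$. Integrating it from time zero, we then get
\[
z_l(0)+\tau(\Delta_l-e_l)\leq(1+\eta)z_l(\tau).
\]
For $h>0$ we add the inequality $h(\Delta_l-e_l)\leq hq_l$ and divide by $h+\tau$. The result is
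\[
\Delta_l-z_l(\tau)/h'\leq e_l+\big(q_l-z_l(0)/h\big)_+.
\]
For $h=0$ the same holds without the last term, and for $\Delta_l\leq e_l$ it is trivial. When $h>0$, the last terms add up to at most $\Phi_h(u_{0,i};\Real)+2N\nu/h$. We sum over $l$, let $\nu\to0$, and take the supremum over the intervals.
\end{proof}

\subsection{Existence}

\begin{definition}
A nonempty closed set $E\subset\Real$ is $(A,p)$-thin if, for every bounded interval $I$ and every $0<r\leq\abs I$, the set $E\cap I$ can be covered by $A(\abs I/r)^p$ intervals of length $r$.
\end{definition}

The Assouad dimension of $E$ is the infimum of the exponents $p$ for which $E$ is $(A,p)$-thin for some $A$.

\begin{theorem}\label{th:exist}
Let all fields be genuinely nonlinear.

(A) There are $\kappa_0,\epsi>0$ and parameters $(\vartheta,\delta,a)$, depending only on the quantities listed in Section \ref{sub:set}, with the following property. If $\kappa\leq\kappa_0$, then $\beta\leq1/2$ and $\D$ contains every $u_0$ with $\norm{u_0}_{L^\infty}\leq\epsi$.

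(B) Let $\kappa$ be arbitrary, and let $A\geq1$, $0<p<1/2$, and $0<\beta_0\leq1/2$. There are $\epsi>0$ and parameters $(\vartheta,\delta,a)$ with $\beta\leq\beta_0$ such that $\D$ contains every $u_0$ which satisfies $\norm{u_0}_{L^\infty}\leq\epsi$ and, for some $(A,p)$-thin set $E$,
\begin{equation}\label{eq:whit}
\TV(u_0;I)\leq\epsi\quad\text{for every interval with }0<\abs I\leq\dist(I,E).
\end{equation}
In both cases \eqref{eq:cl} thus has exactly one global solution in $\K(\vartheta,\delta,a)$, and \eqref{eq:holder} holds.
\end{theorem}

\begin{proof}
The parameters are chosen in Step 3 for (A) and in Step 4 for (B). The number $\epsi$ is chosen last.

\emph{Step 1: Approximation.} For $r\in2^{\mathbb Z}$, let $u_0^r$ be obtained by averaging $u_0$ over the intervals $[kr,(k+1)r)$. Its variation on intervals of length $4r$ is at most $10\epsi$. In case (B) it satisfies \eqref{eq:whit} with $10\epsi$ in place of $\epsi$. Indeed, if $\abs I>4r$, then $\TV(u^r_0;I)\leq\TV(u_0;I+[-r,r])$, and \eqref{eq:whit} applies to both halves of this larger interval.

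By patching together trajectories of $S$, we obtain a solution $u^r$ on $[0,r]$. Its sup norm and its variation on intervals of length $r$ are at most $C\epsi$. In particular,
\begin{equation}\label{eq:start}
d(u^r(r),u^{2r}(r))\leq C\epsi r.
\end{equation}
We prove by induction on $m$ that, for every $r$, the solution $u^r$ extends to $[0,(1+\vartheta/2)^mr]$ and belongs to $\K(\vartheta,\delta,a)$ there. This holds for $m=0$ if $C\epsi\leq a$.

Assume it for $m$, fix $r$, and put $T=(1+\vartheta/2)^mr$ and $T'=(1+\vartheta/2)T$. We truncate $u^r(T)$ to intervals of length $3\vartheta T$ and patch again. By (S1) and Lemma \ref{lem:char}, this extends $u=u^r$ to $[0,T']$ as an element of $\K(\vartheta,C_0\delta,C_0a)$, for some constant $C_0\geq1$. The parameters will be such that $C_0\delta\leq\delta_1$, and such that the exponent in \eqref{eq:growth} for this larger class is at most $1/2$. We have to remove the factor $C_0$.

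\emph{Step 2: The amplitude.} Let $r\leq s\leq T'$, and choose $R\in2^{\mathbb Z}$ with $s\leq R<2s$. By the induction hypothesis, all $u^\rho$ with $\rho\geq2r$ are defined up to time $T'$. From \eqref{eq:growth} and \eqref{eq:start} we get
\[
d(u^r(s),u^R(s))\leq\sum_{\rho\in2^{\mathbb Z},\ r\leq\rho<R}C\epsi\rho\,(s/\rho)^{1/2}\leq C\epsi s.
\]
Since $\abs{u^R(s)}\leq C\epsi$, it follows that $d(u(s)\chi_I,0)\leq C\epsi s$ whenever $\abs I\leq s$. This is also true for $s<r$.

Given $t\in[T,T']$, let $\tau=\vartheta t/4$. We apply (S2) and Proposition \ref{prop:decay} to the truncations of $u(t-\tau)$ to intervals of length $3\tau$. This gives
\[
\norm{u(t)}_{L^\infty}\leq C(\epsi/\vartheta)^{1/2}\leq a,
\]
provided $\epsi$ is small. For every interval $I$ we then have
\begin{equation}\label{eq:pos}
\TV(u(t);I)\leq2\sum_i(Du_i(t))^+(I)+2na.
\end{equation}

\emph{Step 3: The variation in case (A).} Take $\delta=\delta_1/C_0$, $\vartheta=\delta/(16n)$, and $N=\lceil8/\vartheta\rceil$. Let $a=\kappa_0$ be small. For $t\in[T,T']$, put $\tau=t/(2N)$ and $t_k=t/2+k\tau$, and define
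\[
h_0=0,\qquad h_{k+1}=\frac{h_k+\tau}{1+\eta},\qquad\varphi_k=\sup_{\abs I=\tau}\Phi_{h_k}(u_i(t_k);I).
\]
Here $\eta\leq C\kappa_0$ is the number in Lemma \ref{lem:waves} for amplitude $C_0a$ and variation $3\delta_1$.

Since $5\tau<\vartheta t_k$, part (ii) of that lemma applies to the truncations of $u(t_k)$ to intervals of length $5\tau$. It gives $\varphi_{k+1}\leq5\varphi_k+C\kappa_0$. As $\varphi_0=0$, we get $\varphi_N\leq C5^N\kappa_0$. For small $\kappa_0$ we also have $h_N\geq N\tau(1+\eta)^{-N}\geq t/4$. An interval $I$ of length $\vartheta t$ is covered by a bounded number of intervals of length $\tau$, so \eqref{eq:pos} yields
\[
\TV(u(t);I)\leq8n\vartheta+C5^N\kappa_0\leq\delta
\]
if $\kappa_0$ is small enough. The exponent in \eqref{eq:growth} is at most $C\kappa_0$, as required in Step 1.

\emph{Step 4: The variation in case (B).} In this step constants may also depend on $A$ and $p$. Take $\vartheta=1$ and $a=\delta^2$, with $\delta$ small. The exponent in \eqref{eq:growth} is then at most $C\delta\leq\beta_0$. Fix $t\in[T,T']$ and an open interval $I$ of length $t$. Let $I_s$ be $I$ enlarged by $t-s$ on both sides. Put $s_k=2^{-k}t$ for $0\leq k\leq M$, where $\delta^2/2<2^{-M}\leq\delta^2$.

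For each $k$ we partition $I_0$ as follows. We start from three intervals of length $t$, and we bisect an interval $J$ whenever $\abs J>s_k$ and $\dist(J,E)<4\abs J$. Since $E$ is thin, at most $C2^{jp}$ intervals of length $s_j$ are bisected. Hence the partition has at most $C2^{kp}$ elements.

Call an element $J$ \emph{far} if $\dist(J,E)\geq4\abs J$, and \emph{near} otherwise. A near interval has length $s_k$, so that $\TV(u(s_k);J)\leq C\delta$. A far interval has length at least $s_k$, and \eqref{eq:whit} applies to the concentric interval of length $3\abs J$. By (S1) and (S2), it satisfies $\TV(u(s_k);J)\leq C\epsi\leq C\delta^2$. Consequently, for the function $u(s_k)\chi_{I_{s_k}}$ we have
\begin{equation}\label{eq:count}
V\leq C2^{kp}\delta\leq C\delta^{1-2p}\leq\delta_0,\qquad\Gamma_{s_k}\leq C2^{kp}\delta^2.
\end{equation}
So Lemma \ref{lem:waves} applies from time $s_k$ to time $s_{k-1}$, with $\mathcal E\leq C2^{kp}\delta^2$.

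Let $H_0$ be the union of the near intervals for $k=M$, and let
\[
H=H_0+\lambda_i^0(t-s_M)+[-C\delta^2t,C\delta^2t].
\]
Then $\abs H\leq C2^{Mp}\delta^2t\leq C\delta^{2-2p}t$. Starting from $F=I\setminus H$, we apply part (i) of Lemma \ref{lem:waves} $M$ times. The set obtained at time $s_k$ lies in $I_{s_k}$. If the constant in the definition of $H$ is large enough, the set obtained at time $s_M$ does not meet $H_0$, so it is covered by far intervals. Therefore
\[
\TV(u_i(t);I\setminus H)\leq C2^{Mp}\delta^2+C\sum_{k=1}^M2^{kp}\delta^2\leq C\delta^{2-2p}.
\]
On $H$ we use part (ii) of the lemma, from time $t/2$ and with $h=0$. By \eqref{eq:count} for $k=1$,
\[
(Du_i(t))^+(I\cap H)\leq4\abs H/t+C\delta^2\leq C\delta^{2-2p}.
\]
Now \eqref{eq:pos} gives $\TV(u(t);I)\leq C\delta^{2-2p}$. Since $p<1/2$, this is at most $\delta$ for small $\delta$.

\emph{Step 5: The limit.} The induction is complete, so every $u^r$ is a global solution in $\K(\vartheta,\delta,a)$. As $r\to0$, we have $u_0^r\to u_0$ almost everywhere. Lemma \ref{lem:comp} below shows that $u_0\in\D$.
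\end{proof}

\begin{lemma}\label{lem:comp}
Let $u^k$ be global solutions in $\K(\vartheta,\delta,a)$ whose initial data converge weak-$*$ to $u_0$. Then a subsequence converges in $L^1_{\rm loc}$, for every $t>0$, to a solution in $\K(\vartheta,\delta,a)$ with initial data $u_0$.
\end{lemma}

\begin{proof}
For $t$ bounded away from zero, the functions $u^k(t)$ have uniformly bounded local variation. By the equation, they are uniformly Lipschitz continuous in time with values in $L^1_{\rm loc}$. Helly's theorem gives a convergent subsequence, and its limit $u$ is a weak solution with data $u_0$ that satisfies the same bounds. The inequality $d(u^k(t),u^k(0))\leq2at$ passes to the limit and gives weak-$*$ continuity at $t=0$. The identity in (S2) passes to the limit by the $L^1$ continuity of $S$. Thus $u$ is locally a trajectory of $S$ for $t>0$, and it is admissible.
\end{proof}

\section{The topology induced by the metric $d$}\label{sec:top}

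In this section we only assume that $\beta<1$. Genuine nonlinearity was not used in Lemma \ref{lem:comp}. At positive times the metric $d$ controls the $L^2$ distance.

\begin{proposition}
Let $u_0,\bar u_0\in\D$ and $D=d(u_0,\bar u_0)$. If $\abs I<\vartheta t$, then
\[
\norm{\tS_tu_0-\tS_t\bar u_0}_{L^2(I)}^2\leq C\delta\max\{D,(at)^\beta D^{1-\beta}\}.
\]
\end{proposition}

\begin{proof}
Let $w$ be a component of $\tS_tu_0-\tS_t\bar u_0$. We apply \eqref{eq:parts} on $I$, with $\phi=w$ and with $Y$ the primitive of $w$ that vanishes at one end of $I$. Then we use \eqref{eq:holder}.
\end{proof}

\begin{proposition}
The set $\D$ is weak-$*$ compact in $L^\infty$. If $u_0^k\in\D$ converges weak-$*$ to $u_0$, then $\tS_tu_0^k\to\tS_tu_0$ in $L^1_{\rm loc}$ for every $t>0$. Moreover, $\tS_tu_0\to u_0$ in $L^1_{\rm loc}$ as $t\to0$.
\end{proposition}

\begin{proof}
The set $\D$ is bounded, and it is closed by Lemma \ref{lem:comp}. By Theorem \ref{th:uniq}, the limit in that lemma does not depend on the subsequence. This proves the first two claims.

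Let $u(t)=\tS_tu_0$, and let $x$ be a Lebesgue point of $u_0$. The solutions $(s,y)\mapsto u(ts,x+ty)$ belong to $\K(\vartheta,\delta,a)$, and their data converge to the constant $u_0(x)$ as $t\to0$. By the second claim, applied at $s=1$,
\[
\frac1{2t}\int_{x-t}^{x+t}\abs{u(t,y)-u_0(x)}\,dy\to0.
\]
As $x$ is a Lebesgue point, the same holds with $u_0(y)$ in place of $u_0(x)$. We integrate with respect to $x$ over a bounded interval and conclude by dominated convergence.
\end{proof}

\end{document}
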